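\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\let\pa=\partial
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\om{\omega}
\def\ot{\omega^\theta}
\def\al{\alpha}
\def\e{\epsilon}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\dive{\mathop{\rm div}\nolimits}
\def\curl{\mathop{\rm curl}\nolimits}
\def\eqdefa{\buildrel\hbox{\footnotesize def}\over =}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Uniqueness of viscous flows without symmetry]
{Uniqueness without symmetry of viscous flows originating from vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gallay and \v Sver\'ak asked whether the Navier-Stokes flow generated by a circular vortex filament remains unique among three-dimensional solutions whose vorticity is merely bounded in the critical Morrey space. We prove that it does when the circulation is below an absolute constant, however large the competing solution may be. The same holds for any number of disjoint filaments of arbitrary smooth shapes, and for axisymmetric measures of any total mass with small atoms. We do not settle the case of large circulations. There we reduce the question to the straight filament, and we show that all solutions obey a universal energy bound and the local induction law.
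\end{abstract}

\maketitle

\noindent{\sl Keywords: Navier-Stokes equations, vortex filaments, uniqueness, symmetry breaking}

\vskip 0.2cm
\noindent{\sl AMS Subject Classification:} 35Q30, 76D03, 76D17

\section{Introduction}

A vortex filament is a flow whose vorticity is carried by a curve. Its kinetic energy is infinite near every point of the curve, and it does not become smaller when one zooms in. Viscosity smooths such a flow instantly. One would like to know whether it can do so in only one way, and in particular whether a circular filament must give rise to an axisymmetric ring.

We consider the Navier-Stokes equations with unit viscosity,
\begin{equation}\label{NS}
\pa_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad\dive u=0,\qquad(t,x)\in\,]0,T[\,\times\R^3.
\end{equation}
The vorticity $\om\eqdefa\curl u$ satisfies
\begin{equation}\label{vort}
\pa_t\om-\Delta\om=\curl(u\times\om),\qquad
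u(x)=BS[\om](x)\eqdefa\frac1{4\pi}\int\om(y)\times\frac{x-y}{|x-y|^3}\,dy.
\end{equation}
A filament of circulation $\al$ along a curve $\gamma$ is the vector measure $\phi\mapsto\al\int_\gamma\phi\cdot d\ell$. A finite sum of filaments along disjoint, simple, closed, regular $C^1$ curves will be called a \emph{link}. Let $(r,\theta,z)$ be the cylindrical coordinates and $\Omega=\{(r,z)\,|\,r>0\}$. A finite signed measure $\mu$ on $\Omega$ defines the axisymmetric vorticity
$$\langle\om_\mu,\phi\rangle\eqdefa\int_\Omega\int_0^{2\pi}\phi\cdot e_\theta\,r\,d\theta\,d\mu(r,z),$$
and the atoms of $\mu$ correspond to circular filaments.

For the datum $\om_\mu$, Feng and \v Sver\'ak \cite{FS} constructed a global solution when $\mu$ is a Dirac mass. Gallay and \v Sver\'ak treated measures with a small atomic part in \cite{GS15}, and proved uniqueness for one Dirac mass of any size in \cite{GS16}. L\'evy and Liu \cite{LL} extended this to positive combinations of Dirac masses. These theorems compare axisymmetric solutions without swirl only. Like their planar models \cite{GMO,GW,GG}, the large data arguments use the maximum principle for a scalar vorticity equation.

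Without symmetry, the natural substitute for $L^1(\Omega)$ is the Morrey space $\cM$ of Giga and Miyakawa \cite{GM}. It consists of the vector measures on $\R^3$ such that
$$\|\om\|_\cM\eqdefa\sup_{x\in\R^3,\,R>0}R^{-1}|\om|\bigl(B(x,R)\bigr)<\infty.$$
We say that a mild solution of \eqref{vort} on $]0,T[$ (see Definition \ref{defmild}) is \emph{admissible}, with initial vorticity $\om_0$, if
\begin{equation}\label{adm}
\sup_{0<t<T}\|\om(t)\|_\cM<\infty,\quad\mbox{and}\quad\om(t)\to\om_0\ \mbox{ in }\mathcal D'(\R^3)\ \mbox{ as }t\to0.
\end{equation}
We say that it is \emph{regular} if, in addition, $\sup_t\sqrt t\,\|u(t)\|_{L^\infty}<\infty$.

In the sixth comment following Theorem 1.1 of \cite{GS16}, Gallay and \v Sver\'ak ask whether a regular solution starting from a circular filament has to be axisymmetric. They describe this as a difficult open problem, and point out that uniqueness is also open for the straight filament. To our knowledge, the answer was not known for any nonzero circulation. Our first result is the following.

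\begin{theorem}\label{thmring}
{\sl There is an absolute constant $\al_*>0$ with the following property. Let $\mu$ be a finite signed measure on $\Omega$ such that $|\mu(\{x\})|\leq\al_*$ for all $x\in\Omega$. Then \eqref{vort} has a global admissible solution with initial vorticity $\om_\mu$, which is axisymmetric without swirl. Every admissible solution with this initial vorticity coincides with it on its interval of existence.
}\end{theorem}

The constant $\al_*$ does not depend on the bound in \eqref{adm}, on the total mass of $\mu$, or on the number, signs and positions of the filaments. The competing solution is not assumed to be regular.

Theorem \ref{thmring} follows from a statement about general data. We define the density of $\om_0\in\cM$ by
$$\Theta(\om_0)\eqdefa\lim_{\rho\to0}\ \sup_{x\in\R^3,\,R\leq\rho}R^{-1}|\om_0|\bigl(B(x,R)\bigr).$$
For a link or a straight filament, this is twice the largest absolute value of the circulations.

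\begin{theorem}\label{thmgen}
{\sl There are absolute constants $C$ and $\e_*>0$ such that the following holds for every divergence-free $\om_0\in\cM$, with $u_0=BS[\om_0]$.

$i)$ Every admissible solution with initial vorticity $\om_0$ satisfies
\begin{equation}\label{universal}
\frac1R\int_{B(x,R)}\bigl|u(t)-e^{t\Delta}u_0\bigr|^2\,dy\leq C\bigl(1+\|\om_0\|_\cM\bigr)^{20}
\end{equation}
for all $x\in\R^3$, $0<t<T$ and $R\geq\sqrt t$.

$ii)$ If $\Theta(\om_0)<\e_*$, an admissible solution exists for a short time, and any two admissible solutions coincide as long as both exist.
}\end{theorem}

Part $i)$ requires no smallness, and its constant does not depend on the solution. Its proof also shows that the motion of a filament is determined at leading order, whether or not the solution is unique.

\begin{corollary}\label{corLIA}
{\sl Let $\om_0$ be a link of smooth curves $\gamma_i$, parametrized by arclength, with arbitrary circulations $\al_i$. For every admissible solution and every $\phi\in C_c^\infty(\R^3,\R^3)$, we have as $t\to0$
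$$\int\om(t)\cdot\phi\,dx=\sum_i\al_i\int_{\gamma_i^t}\phi\cdot d\ell+O(t),\qquad
\gamma_i^t\eqdefa\gamma_i+\frac{\al_i}{8\pi}\,t|\ln t|\,\gamma_i'\times\gamma_i''.$$
}\end{corollary}

We do not prove uniqueness for large circulations, so that part of the question of \cite{GS16} remains open. We can, however, remove the geometry from it. Call $\al\in\R$ \emph{rigid} if the Oseen vortex
$$\om(t,x)=\frac{\al}{4\pi t}\,e^{-(x_1^2+x_2^2)/4t}\,e_3$$
is the only regular solution on $]0,\infty[$ starting from the filament of circulation $\al$ along the $x_3$ axis. By Theorem \ref{thmgen}, every $\al$ with $2|\al|<\e_*$ is rigid.

\begin{theorem}\label{thmred}
{\sl Let $\om_0$ be a link whose circulations are rigid, or let $\om_0=\om_\mu$, where the mass of each atom of $\mu$ is rigid. Then any two regular solutions with initial vorticity $\om_0$ coincide as long as both exist.
}\end{theorem}

Thus a ring can have two regular evolutions only if the straight filament of the same circulation does.

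Let us compare these statements with earlier three-dimensional results. For small data, the fixed point arguments of \cite{GM,KT} give uniqueness among \emph{small} solutions. For arbitrary circulations, Bedrossian, Germain and Harrop-Griffiths \cite{BGH} construct filament solutions which are unique among those close to the Oseen profile. Bedrossian and Golding \cite{BG} enlarge this class for the straight filament, assuming a stronger form of convergence to the initial datum. Condition \eqref{adm} gives no such information, since it allows a solution which is large at every small scale. The weak-strong uniqueness theorems of \cite{LR,Ba,BT} do handle large solutions, but they need $u_0\in L^2_{\rm loc}$, which excludes filaments. The local induction law was derived for particular viscous solutions in \cite{GS24,FV}.

Large solutions cannot simply be disregarded. Building on \cite{CP}, Cheskidov, Dai and Palasek \cite{CDP} construct periodic solutions which branch off a smooth flow at a time $T_*$, are smooth afterwards, and are bounded by $C(t-T_*)^{-1/2}$. Theorem \ref{thmgen} shows that a bound in $\cM$, of any size, rules out such branching in $\R^3$. On the other hand, the non-uniqueness results of \cite{HWY,CIJP} for large critical data indicate that some restriction on $\om_0$ is needed in part $ii)$.

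The main step is \eqref{universal}. The equation for $v=u-e^{t\Delta}u_0$ allows the energy of $v$ to grow at a rate proportional to itself, and dissipation cannot compete with this when the solution is large. We use instead the difference of the energies of $u$ and $e^{t\Delta}u_0$. Its source is at most $C\|\om_0\|_\cM^2/t$ per unit length, for any solution. Suppose now that $v$ has a large energy $N^2$ per unit length. Since $v$ vanishes weakly at $t=0$, we can show that its energy lies at length scales below $CN^{4/5}\sqrt t$. It is therefore dissipated at a rate of order at least $N^{2/5}/t$, and this bounds $N$.

Several tools are borrowed. The weighted local energy estimate is that of \cite{FL}, see also \cite{LR,JS}. The use of low frequency bounds to force dissipation is Schonbek's Fourier splitting \cite{Sc}, applied here as $t\to0$. Renormalized energies, and the derivation of the binormal motion from the momentum flux, are used for Euler filaments in \cite{JeS}. Theorem \ref{thmred} follows the compactness and rigidity approach of \cite{GW,GS16,BG}, which we also apply to the difference of two solutions.

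We close with our conventions. The letters $C,c$ denote absolute positive constants, $C_M$ a constant depending only on $M$, and $C_0$ a constant which may depend on the solutions at hand. We write $\PP$ for the Leray projector, $R_j$ for the Riesz transforms and $f^*$ for the Hardy-Littlewood maximal function of $f$. Finally, $\langle x\rangle=(1+|x|^2)^{1/2}$.

\section{Decomposition of the solution}

We split the velocity of an admissible solution as
$$u=a+v,\qquad a(t)\eqdefa e^{t\Delta}u_0.$$
In the first subsection we estimate $a$, prove a rough bound on $u$, and use the initial condition to control the low frequencies of $v$. In the second subsection we turn this control into an energy estimate.

\subsection{The linear flow and the initial trace}

\begin{definition}\label{defmild}
{\sl A divergence-free field $\om\in L^\infty_{\rm loc}(]0,T[,L^\infty\cap\cM)$ is a mild solution of \eqref{vort} if, with $u=BS[\om]$ and for all $0<t_0<t<T$,
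$$\om(t)=e^{(t-t_0)\Delta}\om(t_0)+\int_{t_0}^t\curl e^{(t-s)\Delta}(u\times\om)(s)\,ds.$$
}\end{definition}

Cutting the Biot-Savart integral at distance $\rho$ gives $|u|\leq C(\rho\,\om^*+\rho^{-1}\|\om\|_\cM)$. Optimizing in $\rho$, we get Hedberg's inequality
\begin{equation}\label{hedberg}
|u|^2\leq C\|\om\|_\cM\,\om^*.
\end{equation}
In particular, $u$ is bounded on compact time intervals. Moreover,
\begin{equation}\label{duhamel}
u(t)=e^{(t-t_0)\Delta}u(t_0)-\int_{t_0}^te^{(t-s)\Delta}\PP\dive(u\otimes u)(s)\,ds.
\end{equation}
Indeed, both sides are bounded and divergence-free, they have the same curl, and their images by $e^{\tau\Delta}$ tend to zero as $\tau\to\infty$. We recall from \cite[Sections 3 and 4]{KNSS} that a bounded solution of \eqref{duhamel} is determined by $u(t_0)$, and that it is smooth for $t>t_0$, with all derivatives controlled by its $L^\infty$ norm and $t-t_0$.

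We call \emph{rescaling at $(x_0,R)$} the transformation $u\mapsto Ru(R^2t,x_0+Rx)$. It preserves admissibility and the Morrey norm of the vorticity. Set $\chi(x)=\langle x\rangle^{-1}$ and
$$\|f\|_\chi\eqdefa\|\chi f\|_{L^2},\qquad
[f]_R^2\eqdefa\sup_{x_0\in\R^3}\frac1R\int|f(x)|^2\chi\Bigl(\frac{x-x_0}R\Bigr)^2dx.$$
Thus $[v(t)]_R$ is the supremum over $x_0$ of the norm $\|\cdot\|_\chi$ of the rescaled field at time $t/R^2$. Clearly,
\begin{equation}\label{monot}
R\,[f]_R^2\leq R'\,[f]_{R'}^2\qquad\mbox{for }R\leq R'.
\end{equation}

We have $|\nabla\chi|\leq\chi^2$ and $|\Delta\chi^2|\leq C\chi^2$. For $0\leq\sigma<3$, the function $\chi^\sigma$ is an $A_1$ weight. Hence the maximal operator and the Riesz transforms are bounded on $L^q(\chi^\sigma dx)$ for $1<q<\infty$, see \cite[Chapter V]{St}. Let
$$\kappa_L(x)\eqdefa L^{-3}(1+|x|/L)^{-4}.$$
The $A_1$ property gives $\kappa_L*\chi^2\leq C\chi^2$. So convolution with $\kappa_L$ is bounded on $L^q(\chi^2dx)$ for $1\leq q\leq\infty$, uniformly in $L>0$. The kernels of $e^{\tau\Delta}$, $\sqrt\tau\,\nabla e^{\tau\Delta}$ and $\sqrt\tau\,e^{\tau'\Delta}\PP\dive$, for $\tau'\geq\tau$, are all bounded by $C\kappa_{\sqrt\tau}$. Integrating the heat equation in time, we deduce
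\begin{equation}\label{poincare}
\|f\|_\chi\leq\|e^{\tau\Delta}f\|_\chi+C\sqrt\tau\,\|\nabla f\|_\chi.
\end{equation}
Also, $\kappa_L*|f|^2$ is at most $L^{-2}[f]_L^2$ pointwise, and its norm in $L^1(\chi^2dx)$ is at most $C\|f\|_\chi^2$. Therefore
\begin{equation}\label{quad}
\bigl\|\kappa_L*|f|^2\bigr\|_\chi\leq CL^{-1}[f]_L\|f\|_\chi.
\end{equation}

To exploit smallness at small scales only, we use the weaker norm
$$\|\om\|_\cN\eqdefa\sup_{x\in\R^3,\,\rho>0}\frac{|\om|(B(x,\rho))}{\max(\rho,\rho^{5/4})}\leq\|\om\|_\cM.$$

\begin{lemma}\label{lemheat}
{\sl If $\|\om_0\|_\cN\leq\Gamma$, then $a(t)=e^{t\Delta}BS[\om_0]$ satisfies, for $0<t\leq1$,
$$\|a\|_\chi\leq C\Gamma\ln\frac2t,\qquad\sqrt t\,\|\nabla a\|_\chi+t\|\Delta a\|_\chi\leq C\Gamma,\qquad\sqrt t\,\bigl\||a|^2\bigr\|_\chi\leq C\Gamma^2.$$
}\end{lemma}

\begin{proof}
We have $a(t)=\int_t^\infty g(\tau)\,d\tau$, where $g(\tau)=\curl e^{\tau\Delta}\om_0=-\Delta a(\tau)$. Summing over dyadic annuli, and using $e^{\tau\Delta}\chi^2\leq C(1+\tau+|x|^2)^{-1}$, we find
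$$\|g\|_{L^\infty}\leq C\Gamma\tau^{-3/2}(1+\tau)^{1/8},\qquad\|g\|_{L^1(\chi^2dx)}\leq C\Gamma\tau^{-1/2}(1+\tau)^{-3/8}.$$
The same bounds hold for $\sqrt\tau\,\nabla g$. By interpolation,
$$\|g\|_\chi+\sqrt\tau\,\|\nabla g\|_\chi\leq C\Gamma\tau^{-1}(1+\tau)^{-1/8},\qquad\|g\|_{L^4(\chi^2dx)}\leq C\Gamma\tau^{-5/4}.$$
It remains to integrate in $\tau$.
\end{proof}

The logarithm disappears when $a$ is tested against a function with small low frequencies.

\begin{lemma}\label{lemcross}
{\sl Let $\|\om_0\|_\cN\leq\Gamma$ and $|\Phi|+|\nabla\Phi|\leq3\chi^2$. Then, for $0<t\leq1$,
$$\Bigl|\int\Phi f\,a(t)\,dx\Bigr|\leq C\Gamma\Bigl(\|f\|_\chi+\int_{t/2}^{1/2}\|e^{\tau\Delta}f\|_\chi\frac{d\tau}\tau\Bigr).$$
}\end{lemma}

\begin{proof}
Write $a(t)=a(1)-2\int_{t/2}^{1/2}e^{\tau\Delta}\Delta a(\tau)\,d\tau$ and move $e^{\tau\Delta}$ onto $\Phi f$. Since $|\Phi(x-y)-\Phi(x)|\leq C|y|\langle y\rangle^2\chi(x)^2$, we have for $\tau\leq1$
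$$|e^{\tau\Delta}(\Phi f)|\leq C\chi^2\bigl(|e^{\tau\Delta}f|+\sqrt\tau\,\kappa_{\sqrt\tau}*|f|\bigr).$$
We conclude by the Cauchy-Schwarz inequality and Lemma \ref{lemheat}.
\end{proof}

From now on, $M\geq1$ denotes a bound for $\|\om(t)\|_\cM$. By lower semicontinuity, $\|\om_0\|_\cM\leq M$.

\begin{lemma}\label{lemrough}
{\sl Every admissible solution satisfies
\begin{gather}
\frac d{dt}\|u\|_\chi^2+\|\nabla u\|_\chi^2\leq C\bigl(\|u\|_\chi^2+\|u\|_\chi^6\bigr),\label{energy}\\
[u(t)]_R+[v(t)]_R\leq C_M\ln(2R^2/t)\qquad\mbox{for }R\geq\sqrt t.\label{rough}
\end{gather}
}\end{lemma}

\begin{proof}
Since $\nabla u$ is obtained from $\om$ by Riesz transforms, $\|\nabla u\|_\chi^2\leq C\|\om\|_\chi^2\leq CM\|\om\|_{L^\infty}$. By \eqref{poincare} and Lemma \ref{lemheat} applied to $\om(t)$,
\begin{equation}\label{logsob}
y(t)\eqdefa\|u(t)\|_\chi\leq\frac b2\ln\frac2\tau+C\sqrt\tau\,\|\nabla u(t)\|_\chi,\qquad0<\tau\leq1,
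\end{equation}
with $b=CM$. Thus $u$, $\nabla u$ and the pressure $p=R_iR_j(u_iu_j)$ are bounded in $L^2(\chi^2dx)$ on compact time intervals. As $u$ is also bounded there, a cutoff at infinity justifies the identity
$$(y^2)'+2\|\nabla u\|_\chi^2=\int|u|^2\Delta\chi^2\,dx+F,\qquad F\eqdefa\int(|u|^2+2p)\,u\cdot\nabla\chi^2\,dx.$$
The Riesz transforms are bounded on $L^{6/5}(\chi^{12/5}dx)$. Hence the H\"older and Sobolev inequalities give
\begin{equation}\label{flux}
|F|\leq C\|\chi u\|_{L^{12/5}}^2\|\chi u\|_{L^6}\leq C\|u\|_\chi^{3/2}\bigl(\|\nabla u\|_\chi+\|u\|_\chi\bigr)^{3/2},
\end{equation}
and \eqref{energy} follows from Young's inequality.

We can also bound $F$ through \eqref{hedberg}, which gives $\||u|^2\|_\chi+\|p\|_\chi\leq CM\|\nabla u\|_\chi$. This leads to
$$(y^2)'+\|\nabla u\|_\chi^2\leq C_My^2.$$
When $y\geq b$, the choice $\tau=2e^{-y/b}$ in \eqref{logsob} yields $\|\nabla u\|_\chi^2\geq cy^2e^{y/b}$. So there is $y_0$, depending only on $M$, such that $y'\leq-e^{y/b}$ whenever $y\geq y_0$. If $y(t)>y_0$, it follows that $y>y_0$ and $(be^{-y/b})'\geq1$ on the whole interval $]0,t]$. Hence $y(t)\leq b\ln(b/t)$. This proves that $\|u(t)\|_\chi\leq C_M\ln(2/t)$ for $t\leq1$. We obtain \eqref{rough} from Lemma \ref{lemheat} and rescaling.
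\end{proof}

We can now let $t_0\to0$ in \eqref{duhamel}. The kernel of $e^{t\Delta}BS$ is smooth and bounded by $C(t+|x|^2)^{-1}$. When it acts on $\om(t_0)$, the points at distance greater than $\rho$ contribute at most $CM/\rho$. So \eqref{adm} implies that $e^{(t-t_0)\Delta}u(t_0)\to a(t)$ pointwise. By \eqref{rough}, the integral converges absolutely at $s=0$, and
\begin{equation}\label{duhamel0}
v(t)=-\int_0^te^{(t-s)\Delta}\PP\dive(u\otimes u)(s)\,ds.
\end{equation}
In particular, $|e^{\tau\Delta}v(t)|\leq C\tau^{-1/2}\int_0^t\kappa_{\sqrt\tau}*(|v|^2+|a|^2)\,ds$. If $\|\om_0\|_\cN\leq\Gamma$ and $t\leq1$, we deduce from \eqref{quad} and Lemma \ref{lemheat} that
\begin{equation}\label{low}
\|e^{\tau\Delta}v(t)\|_\chi\leq\frac C\tau\int_0^t[v(s)]_{\sqrt\tau}\,\|v(s)\|_\chi\,ds+C\Gamma^2\Bigl(\frac t\tau\Bigr)^{1/2}.
\end{equation}

\subsection{The renormalized energy}

We introduce
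$$E(t)\eqdefa\|u(t)\|_\chi^2-\|a(t)\|_\chi^2=\|v(t)\|_\chi^2+2\int\chi^2a(t)\cdot v(t)\,dx.$$
If $\|\om_0\|_\cN\leq\Gamma$ with $\Gamma\geq1$, the heat equation and Lemma \ref{lemheat} give $-\frac d{dt}\|a\|_\chi^2\leq C\Gamma^2/t$ for $t\leq1$. Together with \eqref{energy}, this gives
\begin{equation}\label{Eineq}
E'+\|\nabla u\|_\chi^2\leq\frac{C\Gamma^2}t+C\|u\|_\chi^6,\qquad t\leq1.
\end{equation}
The singular term on the right does not involve the solution. The next proposition uses this to improve a given bound on $v$. None of its constants depends on $M$.

\begin{proposition}\label{propimprove}
{\sl There is an absolute constant $c_1\in\,]0,1]$ with the following property. Let $\Gamma,K\geq1$ and $N>0$, let $t_1\in\,]0,T[$ satisfy $Kt_1\leq1$, and let $0\leq\delta\leq c_1/(4K)$. Set $N(t)=N(t_1/t)^\delta$. Assume that $\|\om_0\|_\cN\leq\Gamma$ and that
\begin{equation}\label{hyp}
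\|v(t)\|_\chi\leq N(t),\qquad\|e^{\tau\Delta}v(t)\|_\chi\leq\frac{N(t)}{10}\Bigl(\frac{Kt}\tau\Bigr)^{1/2}
\end{equation}
whenever $0<t\leq t_1$ and $Kt\leq\tau\leq1$. Then
\begin{equation}\label{improve}
\|v(t_1)\|_\chi^2\leq\frac{N^2}8+CK\Gamma^2+C\int_0^{t_1}\|u(t)\|_\chi^6\,dt.
\end{equation}
}\end{proposition}

\begin{proof}
We apply Lemma \ref{lemcross} with $\Phi=\chi^2$. We use the first bound in \eqref{hyp} for $\tau\leq Kt$, and the second one for $\tau\geq Kt$. This gives
\begin{equation}\label{Ev}
\bigl|E(t)-\|v(t)\|_\chi^2\bigr|\leq C\Gamma N(t)\ln(2K)\leq\frac{N(t)^2}{100}+CK\Gamma^2.
\end{equation}
Next, \eqref{poincare} with $\tau=Kt$, \eqref{hyp} and the bound on $\nabla a$ give
$$\|v(t)\|_\chi^2\leq\frac{N(t)^2}{50}+CKt\|\nabla u(t)\|_\chi^2+CK\Gamma^2.$$
Hence there is an absolute constant $c_1\in\,]0,1]$ such that, with $\beta=c_1/K$,
$$E(t)\leq\frac t\beta\|\nabla u(t)\|_\chi^2+\frac3{100}N(t)^2+CK\Gamma^2.$$
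Inserting this in \eqref{Eineq}, we obtain
$$\bigl(t^\beta E\bigr)'\leq\beta t^{\beta-1}\Bigl(\frac3{100}N(t)^2+CK\Gamma^2\Bigr)+Ct^\beta\|u\|_\chi^6.$$
Since $2\delta\leq\beta/2$, we have $t^\beta E(t)\to0$ as $t\to0$, and $\int_0^{t_1}\beta t^{\beta-1}N(t)^2dt\leq2t_1^\beta N^2$. Therefore
$$E(t_1)\leq\frac6{100}N^2+CK\Gamma^2+C\int_0^{t_1}\|u\|_\chi^6\,dt,$$
and \eqref{improve} follows from \eqref{Ev}.
\end{proof}

\section{Proofs of the main results}

In the first subsection we apply Proposition \ref{propimprove} twice, once to remove the logarithm from \eqref{rough} and once to remove the dependence on $M$. Uniqueness is proved in the second subsection, and the reduction to the straight filament in the third.

\subsection{Short time asymptotics}

\begin{proposition}\label{propfinite}
{\sl Every admissible solution satisfies $[v(t)]_R\leq C_M$ for $0<t<T$ and $R\geq\sqrt t$.
}\end{proposition}

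\begin{proof}
By rescaling, it is enough to bound $\|v(t_*)\|_\chi$ for $t_*\leq1$. Let $K\geq1$ be a constant depending only on $M$, to be fixed below, and let $\delta=c_1/(4K)$. In view of \eqref{rough}, we may assume that $Kt_*\leq1$, and
$$S\eqdefa\sup_{0<t\leq t_*}t^\delta\|v(t)\|_\chi$$
is finite. Choose $t_1\leq t_*$ such that $t_1^\delta\|v(t_1)\|_\chi\geq S/2$, and set $N=St_1^{-\delta}$. Then
$$\|v(t_*)\|_\chi\leq N\leq2\|v(t_1)\|_\chi,$$
and the first bound in \eqref{hyp} holds. We may assume that $N\geq1$.

By \eqref{rough}, $[v(s)]_{\sqrt\tau}\leq C_M(\tau/s)^{1/4}$ for $s\leq\tau$. So \eqref{low}, with $\Gamma=M$, gives for $t\leq\min(t_1,\tau)$
$$\|e^{\tau\Delta}v(t)\|_\chi\leq\frac{C_M}{\tau^{3/4}}\int_0^t\frac{N(s)}{s^{1/4}}\,ds+CM^2\Bigl(\frac t\tau\Bigr)^{1/2}\leq C_M'N(t)\Bigl(\frac t\tau\Bigr)^{1/2}.$$
Here $C_M'\geq1$ does not depend on $K$, because $\delta\leq1/4$. We fix $K=(10C_M')^2$, so that \eqref{hyp} holds. The integral in \eqref{improve} is at most $C_M$ by \eqref{rough}. Thus $N^2/4\leq N^2/8+C_M$, which bounds $N$.
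\end{proof}

\begin{proposition}\label{propuniv}
{\sl Let $\Gamma\geq1$ and $R_0\in\,]0,\infty]$, and assume that
\begin{equation}\label{HR}
|\om_0|\bigl(B(x,\rho)\bigr)\leq\Gamma\rho\,\max(1,\rho/R_0)^{1/4}\qquad\mbox{for all }x\in\R^3,\ \rho>0.
\end{equation}
For every admissible solution there is $t_0>0$, equal to $T$ if $R_0=\infty$, such that
$$[v(t)]_R\leq C\Gamma^{10}\qquad\mbox{for }0<t<t_0\ \mbox{ and }\ \sqrt t\leq R\leq R_0.$$
}\end{proposition}

\begin{proof}
Let $A,B\geq1$ be large absolute constants, to be chosen in this order. Take an integer $k\geq0$ such that $N_0=2^{k/2}B\Gamma^5$ exceeds the constant of Proposition \ref{propfinite}. Set $t_0=\min\bigl(T,R_0^2/(AN_0^2)^2\bigr)$ and consider the property
$$\mathcal P(N):\qquad[v(t)]_R\leq N\quad\mbox{whenever}\quad0<t<t_0\ \mbox{ and }\ AN^2\sqrt t\leq R\leq R_0.$$
We know that $\mathcal P(N_0)$ holds. We claim that $\mathcal P(N)$ implies $\mathcal P(N/\sqrt2)$ as long as $B\Gamma^5\leq N\leq N_0$.

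Set $\lambda=AN^2$ and $K=\lambda^{4/5}$. Take a time and a radius $R$ in the range of $\mathcal P(N)$, and rescale at $(x_0,R)$ for an arbitrary $x_0$. In the new variables this time becomes some $t_1\leq\lambda^{-2}$, and \eqref{HR} gives $\|\om_0\|_\cN\leq\Gamma$. Moreover, $[v(s)]_L\leq N$ if $s\leq t_1$ and $\lambda\sqrt s\leq L\leq1$. In particular, $\|v(s)\|_\chi\leq N$ for $s\leq t_1$.

Let $s\leq t\leq t_1$ and $Kt\leq\tau\leq1$. By \eqref{monot} with the radii $\sqrt\tau$ and $\max(\sqrt\tau,\lambda\sqrt t)$, we have
$$[v(s)]_{\sqrt\tau}\leq(\lambda K^{-1/2})^{1/2}N=\lambda^{3/10}N.$$
Since $t/\tau\leq K^{-1}(Kt/\tau)^{1/2}$ and $\lambda^{3/10}K^{-1}=A^{-1/2}N^{-1}$, estimate \eqref{low} gives
$$\|e^{\tau\Delta}v(t)\|_\chi\leq C\bigl(A^{-1/2}N+\Gamma^2\bigr)\Bigl(\frac{Kt}\tau\Bigr)^{1/2}.$$
Thus \eqref{hyp} holds with $\delta=0$ if $A$ and $B$ are large enough. By Lemma \ref{lemheat},
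$$\int_0^{t_1}\|u\|_\chi^6\,dt\leq C(N^6\lambda^{-2}+\Gamma^6)=C(A^{-2}N^2+\Gamma^6).$$
Proposition \ref{propimprove} and the inequality $\Gamma\leq(N/B)^{1/5}$ now give
\begin{align*}
\|v(t_1)\|_\chi^2&\leq\frac{N^2}8+C\bigl(A^{4/5}N^{8/5}\Gamma^2+A^{-2}N^2+\Gamma^6\bigr)\\
&\leq\Bigl(\frac18+CA^{4/5}B^{-2/5}+CA^{-2}+CB^{-6/5}\Bigr)N^2\leq\frac{N^2}4,
\end{align*}
provided that $A$, and then $B$, are large enough.

In the original variables, we have proved that $[v(t)]_R\leq N/2$ in the range of $\mathcal P(N)$. Since $\lambda\sqrt{t_0}\leq R_0$, it follows from \eqref{monot} that $[v(t)]_R\leq N/\sqrt2$ for $\frac12\lambda\sqrt t\leq R\leq R_0$. This is $\mathcal P(N/\sqrt2)$.

After $k$ steps we reach $\mathcal P(N)$ with $N=B\Gamma^5$. One more use of \eqref{monot} gives $[v(t)]_R^2\leq AN^4$ for $\sqrt t\leq R\leq R_0$.
\end{proof}

Taking $\Gamma=1+\|\om_0\|_\cM$ and $R_0=\infty$, we obtain part $i)$ of Theorem \ref{thmgen}.

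\begin{proof}[Proof of Corollary \ref{corLIA}]
With $\psi=\curl\phi$, we have
\begin{equation}\label{weak}
\frac d{dt}\int\om\cdot\phi\,dx=\int u\otimes u:\nabla\psi\,dx+\int\om\cdot\Delta\phi\,dx,
\end{equation}
and the last term is bounded. Proposition \ref{propfinite} and \eqref{low} give $\|v(t)\|_\chi\leq C_0$ and $\|e^{\tau\Delta}v(t)\|_\chi\leq C_0(t/\tau)^{1/2}$ for $t\leq\tau\leq1$. By Lemma \ref{lemcross}, we may therefore replace $u\otimes u$ by $a\otimes a$ in \eqref{weak}, with a bounded error.

Let $d(x)$ be the distance to the link. We have $|a|\leq C_0t^{-1/2}$ and $|u_0|\leq C_0d^{-1}$. Also $|\pa_ta|=|\curl e^{t\Delta}\om_0|\leq C_0d^{-3}$, so that $|a-u_0|\leq C_0td^{-3}$. Hence we may replace $a\otimes a$ by $u_0\otimes u_0\,\mathbf 1_{d>\sqrt t}$, again with a bounded error. At a point $\gamma_i(s)+y$ with $y\perp\gamma_i'(s)$ and $|y|$ small, the classical expansion of the Biot-Savart integral (see \cite[Section 7.1]{Bat}) reads
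$$u_0=\frac{\al_i}{2\pi}\frac{\gamma_i'\times y}{|y|^2}+O\bigl(\bigl|\ln|y|\bigr|\bigr).$$
The volume element is $(1+O(|y|))\,ds\,dy$. Integrating in $y$, we see that the right-hand side of \eqref{weak} equals, up to a bounded term,
$$\sum_i\frac{\al_i^2}{8\pi}|\ln t|\int(I-\gamma_i'\otimes\gamma_i'):\nabla\psi(\gamma_i)\,ds=\sum_i\frac{\al_i^2}{8\pi}|\ln t|\int\psi(\gamma_i)\cdot\gamma_i''\,ds,$$
where we used $\dive\psi=0$. On the other hand, the first variation of $\int_{\gamma_i}\phi\cdot d\ell$ in a direction $V$ is $\int\psi(\gamma_i)\cdot(V\times\gamma_i')\,ds$, and $(\gamma_i'\times\gamma_i'')\times\gamma_i'=\gamma_i''$. An integration in time concludes the proof.
\end{proof}

\subsection{Uniqueness}

We need one small solution to compare with. The construction is that of \cite{GM}, carried out in the norm of $\cN$.

\begin{lemma}\label{lemsmall}
{\sl There is an absolute constant $\e_0\in\,]0,1]$ such that, if $\om_0\in\cM$ is divergence-free and $\|\om_0\|_\cN\leq\e\leq\e_0$, there is an admissible solution on $]0,1[$ whose velocity $U$ satisfies $\|U(t)\|_{L^\infty}\leq C\e t^{-1/2}$. If $\om_0=\om_\mu$, this solution is axisymmetric without swirl and $\ot$ is bounded in $L^1(\Omega,drdz)$.
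}\end{lemma}

\begin{proof}
Set $\|\om\|_Y=\sup_{0<t<1}\bigl(\|\om(t)\|_\cN+t\|\om(t)\|_{L^\infty}\bigr)$ and
$$Q(\om,\om')(t)=\int_0^t\curl e^{(t-s)\Delta}\bigl(BS[\om]\times\om'\bigr)(s)\,ds.$$
Cutting the Biot-Savart integral at distance $\sqrt s$ gives $\|BS[\om(s)]\|_{L^\infty}\leq Cs^{-1/2}\|\om\|_Y$. For $\tau\leq1$, the operator $\nabla e^{\tau\Delta}$ has norm at most $C\tau^{-1/2}$ on $\cN$, $\cM$ and $L^\infty$, and at most $C\tau^{-3/2}$ from $\cN$ to $L^\infty$. Using the last bound for $s<t/2$, we get
$$\|Q(\om,\om')\|_Y\leq C\|\om\|_Y\|\om'\|_Y,\qquad\sup_t\|Q(\om,\om')\|_\cM\leq C\|\om\|_Y\sup_t\|\om'\|_\cM.$$
Also $\|e^{t\Delta}\om_0\|_Y\leq C\e$. So, if $\e_0$ is small, the Picard iterates for $\om=e^{t\Delta}\om_0+Q(\om,\om)$ converge in a ball of radius $C\e$ of $Y$, and they stay bounded by $2\|\om_0\|_\cM$ in $\cM$. The initial datum is attained, because $Q(\om,\om)(t)$ is the curl of a field of size $O(\sqrt t)$ in $\cN$.

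If $\om_0=\om_\mu$, the iterates have the form $\ot e_\theta$, and $\curl(u\times\om)=-\dive_*(u\ot)e_\theta$, where $\dive_*f=\pa_rf^r+\pa_zf^z$. The semigroup $S(t)$ induced by $e^{t\Delta}$ on such fields satisfies
$$\|S(t)\mu\|_{L^1(\Omega)}\leq C\|\mu\|_{\rm tv},\qquad\|S(t)\dive_*f\|_{L^1(\Omega)}\leq Ct^{-1/2}\|f\|_{L^1(\Omega)},$$
see \cite[Section 3]{GS15}. Hence the iterates stay bounded in $L^1(\Omega)$ as well.
\end{proof}

\begin{proof}[Proof of part $ii)$ of Theorem \ref{thmgen}]
Let $\e=\e_*\leq\e_0$, to be fixed at the end, and assume that $\Theta(\om_0)<\e$. There is $\rho_0>0$ such that $|\om_0|(B(x,\rho))\leq\e\rho$ for all $x$ and all $\rho\leq\rho_0$. Choose $R_0\leq\rho_0$ with $\e(\rho_0/R_0)^{1/4}\geq\|\om_0\|_\cM$. After rescaling at $(0,R_0)$, we have $\|\om_0\|_\cN\leq\e$. Lemma \ref{lemsmall} then provides an admissible solution, with velocity $U$.

Let $u$ be the velocity of any other admissible solution, and set $w=u-U$. We apply Proposition \ref{propuniv} to both solutions, with $\Gamma=R_0=1$. We find $t_0>0$ such that
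\begin{equation}\label{wbound}
[w(t)]_R\leq C\qquad\mbox{for }0<t<t_0,\quad\sqrt t\leq R\leq1,
\end{equation}
where $C$ is absolute. For some $t_1<\min(t_0,\e^2)$, set
$$y(t)=\|w(t)\|_\chi^2,\qquad m=\sup_{0<t\leq t_1}y(t)\leq C.$$

We first estimate the low frequencies of $w$. Subtract the identities \eqref{duhamel0} for $u$ and $U$, and note that $|u\otimes u-U\otimes U|\leq|w|^2+2|U||w|$. By \eqref{quad} and \eqref{wbound}, for $t\leq t_1$ and $t\leq\tau\leq1$,
$$\|e^{\tau\Delta}w(t)\|_\chi\leq C\int_0^t\Bigl(\frac1\tau+\frac1{\sqrt{\tau s}}\Bigr)\|w(s)\|_\chi\,ds\leq C\Bigl(\frac{mt}\tau\Bigr)^{1/2}.$$
Take $\tau=Kt$ with a large absolute constant $K$, and require that $Kt_1\leq1$. Then \eqref{poincare} gives an absolute constant $\beta>0$ such that
\begin{equation}\label{gap}
y(t)\leq\frac m4+\frac t\beta\|\nabla w(t)\|_\chi^2,\qquad0<t\leq t_1.
\end{equation}

Next, $\pa_tw+u\cdot\nabla w+w\cdot\nabla U+\nabla q=\Delta w$, with $q=R_iR_j(w_iw_j+2U_iw_j)$. Therefore
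\begin{align*}
y'+2\|\nabla w\|_\chi^2={}&\int|w|^2\Delta\chi^2\,dx+2\int\chi^2(w\cdot\nabla w)\cdot U\,dx\\
&+\int\bigl(|w|^2(w+U)+2(q+U\cdot w)\,w\bigr)\cdot\nabla\chi^2\,dx.
\end{align*}
The terms which are cubic in $w$ are estimated as in \eqref{flux}. Those containing $U$ are at most $C\|U\|_{L^\infty}\|w\|_\chi(\|\nabla w\|_\chi+\|w\|_\chi)$. Since $y\leq C$ and $t\leq\e^2$, Young's inequality gives
$$y'+\|\nabla w\|_\chi^2\leq C\Bigl(\frac{\e^2}t+1+y^2\Bigr)y\leq\frac{C\e^2m}t.$$
Combining this with \eqref{gap}, we obtain
$$(t^\beta y)'\leq\beta t^{\beta-1}\Bigl(\frac14+\frac{C\e^2}\beta\Bigr)m.$$
We now fix $\e_*$ so that $C\e_*^2\leq\beta/4$. As $y$ is bounded, we may integrate from $0$, and we get $y\leq m/2$ on $]0,t_1]$. Hence $m=0$.

Any two admissible solutions thus agree with $U$ for small times. They agree afterwards by the uniqueness of bounded solutions of \eqref{duhamel}.
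\end{proof}

\begin{proof}[Proof of Theorem \ref{thmring}]
A circle meets a ball of radius $R$ along an arc of length at most $2\pi R$. Let $D(x,R)$ be the disc of radius $R$ in the $(r,z)$ plane centered at the point $(r,z)$ associated with $x$. Then
\begin{equation}\label{axi}
|\om_\mu|\bigl(B(x,R)\bigr)\leq2\pi R\,|\mu|\bigl(D(x,R)\cap\Omega\bigr).
\end{equation}
As $R\to0$, the largest mass given by the finite measure $|\mu|$ to a disc of radius $R$ tends to the mass of its largest atom. So $\|\om_\mu\|_\cM\leq2\pi\|\mu\|_{\rm tv}$ and $\Theta(\om_\mu)\leq2\pi\al_*$. We take $\al_*=\e_*/7$. Theorem \ref{thmgen} gives uniqueness, and Lemma \ref{lemsmall} gives, after a dilation, a local axisymmetric solution without swirl which is bounded in $L^1(\Omega)$.

By \cite[Theorem 1.1]{GS15}, any datum in $L^1(\Omega)$ generates an axisymmetric mild solution in $C([0,\infty[,L^1(\Omega))\cap C(]0,\infty[,L^\infty(\Omega))$, whose $L^1$ norm never exceeds the initial one. By \eqref{axi}, this solution is admissible. Take as datum the value of our local solution at a positive time. This datum is bounded, so its density is zero, and the two solutions agree on their common interval by Theorem \ref{thmgen}. This gives the global extension.
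\end{proof}

\subsection{Large circulations}

In this subsection all solutions are regular. We first record two compactness properties.

(a) Consider regular solutions on $]0,T_k[$, with $T_k\to\infty$, such that $\|\om_k(t)\|_\cM\leq M$ and $\sqrt t\,\|u_k(t)\|_{L^\infty}\leq M$. Assume that their initial vorticities converge in $\mathcal D'$. By the derivative bounds recalled after \eqref{duhamel}, a subsequence converges in $C^\infty_{\rm loc}(]0,\infty[\times\R^3)$. The tails of the Biot-Savart integrals are uniformly small, so the limit is a mild solution with the same bounds. By \eqref{vort}, for each test function $\phi$,
$$|\langle\om_k(t)-\om_k(0),\phi\rangle|\leq C_{\phi,M}(t+\sqrt t).$$
Hence the limit is a regular solution whose initial vorticity is $\lim\om_k(0)$.

(b) Let $u_k$ and $u_k'$ be two convergent sequences as in (a). Let $W_k$ satisfy, for $0<t\leq1$,
\begin{equation}\label{Wk}
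|W_k|\leq t^{-1/2},\qquad W_k(t)=-\int_0^te^{(t-s)\Delta}\PP\dive(u_k\otimes W_k+W_k\otimes u_k')\,ds.
\end{equation}
Since $\kappa_L*|x|^{-2}\leq C(L+|x|)^{-2}$, we have $\kappa_L*(|u_k|+|u_k'|)\leq CM/L$. So the times $s\leq\eta\leq t/2$ contribute at most $CM\sqrt\eta/t$ to the integral. The remaining part is the convolution of a uniformly bounded function with a kernel which is integrable in space and time. Thus $(W_k)$ is equicontinuous on compact subsets of $]0,1]\times\R^3$, and we can pass to the limit in \eqref{Wk} along a subsequence.

We also need a Liouville property of the linearized equation, valid for all circulations.

\begin{lemma}\label{lemlin}
{\sl Let $U$ be the velocity of an Oseen vortex with any circulation $\al\in\R$. Let $W$ be continuous on $]0,1]\times\R^3$, with $\sqrt t\,|W|$ bounded, and assume that
\begin{equation}\label{lin}
W(t)=-\int_0^te^{(t-s)\Delta}\PP\dive(U\otimes W+W\otimes U)\,ds.
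\end{equation}
Then $W=0$.
}\end{lemma}

\begin{proof}
We take the $x_3$ axis as the axis of the vortex.

\noindent\textbf{Step 1:} $W$ depends only on $t$ and $y=(x_1,x_2)$.

We have $|U|\leq C_0t^{-1/2}\langle y/\sqrt t\rangle^{-1}$. After integration in $x_3$, the kernel in \eqref{lin} is bounded by $C(\sqrt{t-s}+|y-y'|)^{-3}$. We claim that
\begin{equation}\label{decay}
|W(t,y)|\leq C_0t^{-1/2}\langle y/\sqrt t\rangle^{-j}\qquad\mbox{for }j=0,1,2,3.
\end{equation}
Assume this for some $j\leq2$. By scaling, it is enough to prove the next case for $t=1$ and $|y|\geq1$. For $s\leq1$, we have $|U||W|(s,y')\leq C_0s^{-1/2}|y'|^{-1}\langle y'\rangle^{-j}$. The region $|y'|\geq|y|/2$ therefore contributes at most $C_0|y|^{-j-1}$ to \eqref{lin}. The region $|y'|\leq|y|/2$ contributes at most
$$C_0|y|^{-3}\int_0^{|y|}\langle\rho\rangle^{-j}d\rho\leq C_0|y|^{-j-1}.$$
This proves \eqref{decay}.

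The third component solves $\pa_tW_3+U\cdot\nabla W_3=\Delta W_3$, so its norm in $L^1(\R^2)$ is nonincreasing. By \eqref{decay}, this norm is $O(\sqrt t)$. Thus $W_3=0$.

For the horizontal components, write $W=t^{-1/2}V(\sigma,\xi)$ with $\sigma=\ln t$ and $\xi=y/\sqrt t$, and set $Z=\pa_1V_2-\pa_2V_1$. By parabolic smoothing, all derivatives of $V$ are bounded for $\sigma\leq0$. Interpolating with \eqref{decay} on unit discs, we get $|Z|\leq C_0\langle\xi\rangle^{-11/4}$. So $Z$ is a bounded continuous function of $\sigma\leq0$ with values in $L^2(\langle\xi\rangle^3d\xi)$, it has zero mean, and $V$ is its planar Biot-Savart velocity. It solves
$$\pa_\sigma Z+\al\bigl(V^G\cdot\nabla Z+V\cdot\nabla G\bigr)=\Delta Z+\frac\xi2\cdot\nabla Z+Z,$$
where $G=\frac1{4\pi}e^{-|\xi|^2/4}$ and $V^G$ is the velocity of $G$.

We now use the following result, see \cite[Section 4]{GW} and \cite[Section 4]{GG}. For every $\al\in\R$ and $\ell>1$, this equation generates a strongly continuous semigroup on $L^2(\langle\xi\rangle^{2\ell}d\xi)$, whose restriction to functions of zero mean decays exponentially in operator norm. We take $\ell=3/2$ and let the initial time tend to $-\infty$. This gives $Z=0$, hence $W=0$.

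\noindent\textbf{Step 2:} the general case.

Equation \eqref{lin} commutes with convolutions in $x_3$. Using an approximate identity with compactly supported Fourier transform, we may assume, by Bernstein's inequality, that $\|\pa_3W(t)\|_{L^\infty}\leq C_0\|W(t)\|_{L^\infty}$. Suppose that $W\neq0$. By Gronwall's lemma, $W$ cannot vanish on an initial time interval, so
$$m_k\eqdefa\sup_{0<t\leq1/k}\sqrt t\,\|W(t)\|_{L^\infty}>0.$$
Choose $t_k\leq1/k$ and $x_k$ with $\sqrt{t_k}\,|W(t_k,x_k)|\geq m_k/2$, and set
\begin{equation}\label{blow}
W_k(t,x)=m_k^{-1}\sqrt{t_k}\,W(t_kt,x_k+\sqrt{t_k}\,x).
\end{equation}
Then $W_k$ satisfies \eqref{Wk}, where $u_k=u_k'$ is a translate of $U$. Along a subsequence, these translates converge to a translate of $U$ or to zero. Moreover, $|\pa_3W_k|\leq C_0(t_k/t)^{1/2}$. By (b), we obtain in the limit a solution of an equation of the form \eqref{lin} which is independent of $x_3$ and does not vanish at $(1,0)$. This contradicts Step 1.
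\end{proof}

\begin{proof}[Proof of Theorem \ref{thmred}]
Let $u$ and $u'$ be the velocities of two regular solutions, and suppose that $W=u-u'\neq0$. By the uniqueness of bounded solutions of \eqref{duhamel}, $W$ does not vanish on any initial time interval. For large $k$, define $m_k$, $t_k$, $x_k$ and $W_k$ as in \eqref{blow}. Let $u_k$ and $u_k'$ be the rescalings of $u$ and $u'$ at $(x_k,\sqrt{t_k})$. By \eqref{duhamel0}, the relations \eqref{Wk} hold, and $|W_k(1,0)|\geq1/2$.

Along a subsequence, the rescalings of $\om_0$ converge either to zero or to a straight filament with a rigid circulation. This is clear for a link. If $\om_0=\om_\mu$, we may assume that the coordinates $(r,z)$ of $x_k$ converge to some $\bar x\in\overline\Omega\cup\{\infty\}$. Let $\mu'$ be the measure $\mu$ with its atom at $\bar x$, if there is one, removed. For each $\rho>0$, we have $|\mu'|(D(x_k,\rho\sqrt{t_k})\cap\Omega)\to0$. So the rescalings of $\om_{\mu'}$ tend to zero by \eqref{axi}, and we are left with at most one circle, which is a link.

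By (a), subsequences of $u_k$ and $u_k'$ converge to regular solutions on $]0,\infty[$ with this limiting datum. Recall that $0$ is rigid by Theorem \ref{thmgen}. Hence both limits are the same Oseen vortex $U$, possibly with zero circulation. By (b), a subsequence of $W_k$ converges to a nonzero solution of \eqref{lin}. This contradicts Lemma \ref{lemlin}, and the proof is complete.
\end{proof}

\end{document}
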